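\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\no}[1]{{:}\,#1\,{:}}

\begin{document}

\begin{center}
{\Large\bf Five-dimensional AGT Relation\\[3pt] and\\[6pt]
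the Deformed $\cW$-Algebras of Type $D$ and $E$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the five-dimensional AGT relation for pure gauge theory with gauge
group ${\rm Spin}(2N)$ $(N\ge4)$, $E_6$, $E_7$ or $E_8$. The deformed
$\cW$-algebra has a unique Gaiotto state attached to the trivalent node of the
Dynkin diagram. Its inner product equals the $K$-theoretic instanton partition
function, for all instanton numbers and generic $(q,t)$. We also obtain an
explicit Zamolodchikov-type recursion for these partition functions.
\end{abstract}

\section{Introduction}

The AGT relation \cite{AGT}, in the form given by Gaiotto \cite{Gai}, expresses
the instanton partition function of 4D pure gauge theory as the norm of a
Whittaker vector. It was formulated for all gauge groups in \cite{KMST}, and
proved for type $A$ in \cite{SV,MO} and for all simply-laced groups in
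\cite{BFN}.

Awata and Yamada \cite{AY} conjectured a 5D version for $SU(2)$, based on the
deformed Virasoro algebra \cite{SKAO}, and Yanagida proved it \cite{Yan}. Taki
proposed the extension to $SU(N)$ \cite{Taki}, and Negu\c t established the 5D
correspondence for unitary groups, including matter \cite{Neg}. For other groups
a relation with the deformed $\cW$-algebras of Frenkel and Reshetikhin \cite{FR}
is expected on physical grounds \cite{Tan}. We know of no proof for any of them.

In this paper we settle the remaining simply-laced cases. Let $\bG$ be of type
$D_N$ $(N\ge4)$ or $E_{6,7,8}$, let $h$ be its Coxeter number, and let $k$ be
the trivalent node. Let $T_i(z)=\sum_mT_{i,m}z^{-m}$ be the fundamental
currents. We show that the conditions
\begin{equation}
T_{i,m}|G\rangle=\delta_{i,k}\,\delta_{m,1}\,\Lambda^h|G\rangle\quad(m\ge1),
\qquad |G\rangle=|0\rangle+\cdots
\label{eq:G}
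\end{equation}
have a unique solution, and that
\begin{equation}
\langle G|G\rangle=\sum_{n\ge0}\big((q/t)^{h/2}\Lambda^{2h}\big)^nZ_n .
\label{eq:main}
\end{equation}
Here $Z_n$ is the character of the ring of functions on the moduli space of
framed $\bG$-instantons of charge $n$.

We compare the poles of the two sides, as was done for $SU(2)$ in
\cite{Pog,FL,Yan}. The new point is that in higher rank the residues on the
algebraic side need not be computed. Their qualitative properties, together with
one constant at level one, determine them.

Several ingredients come from earlier work. The currents are Nekrasov's
$qq$-characters \cite{Nek} in the operator form of Kimura and Pestun \cite{KP};
see \cite{Ass} for recent explicit formulas. The Kac determinant was found by
Bouwknegt and Pilch \cite{BP} under an assumption on the currents, so we include
a proof. The choice of the node $k$ is suggested by the relativistic Toda
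spectral curves \cite{Bri,BO}. On the gauge side we adapt the fixed point
recursion of Givental and Lee \cite{Giv,GL}, following the link between
instanton counting and $J$-functions in \cite{Br,BF}. The 4D $SU(N)$ analog of
our residue formula is in \cite{SB}.

Section 2 recalls the $SU(2)$ case. In section 3 we construct $|G\rangle$ and
prove \eqref{eq:main}. Section 4 gives the recursion and some open problems.
Appendix A proves the two properties of the currents that we use, and
Appendix B determines the poles of $Z_n$.

\section{Review of the $SU(2)$ case}

Throughout, $q$ and $t$ are indeterminates and $\bF$ is an algebraic closure of
$\bC(q,t)$. We fix $q^{1/2},t^{1/2}$ and put
\[
q_1=q,\qquad q_2=t^{-1},\qquad p=q_1q_2,\qquad
c_m=p^{-m/2}(1-q_1^m)(1-q_2^m).
\]
Take bosons with $[y_m,y_{-m}]=-c_m/m(p^{m/2}+p^{-m/2})$ and let
$Y(z)=\no{\exp\sum_{m\ne0}y_mz^{-m}}$. The deformed Virasoro current is
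\[
T(z)=Q^{1/2}\,Y(z)+Q^{-1/2}\,\no{Y(pz)^{-1}} .
\]
The state of \cite{AY} satisfies $T_m|G\rangle=\delta_{m,1}\Lambda^2|G\rangle$
for $m\ge1$. In our normalization the Awata--Yamada relation is
\eqref{eq:main} with $h=2$. Its first term is
\[
Z_1=\frac{1+p}{(1-q_1)(1-q_2)(1-pQ)(1-p/Q)} .
\]

At level $n$ both sides have simple poles at $Q^{\pm1}=q_1^rq_2^s$ with
$rs\le n$. Each residue is a constant times a value of the term of level $n-rs$.
The proof in \cite{Yan} computes these constants on both sides, using the exact
normalization of singular vectors. In higher rank the constants become functions
of the remaining Coulomb parameters, and we will exploit this dependence.

\section{Gauge groups of type $D$ and $E$}

Let $\bG$ be simply connected, with maximal torus $\bT$, Weyl group $W$ and root
system $\Phi$. The simple roots are $\alpha_i$, the fundamental weights are
$\omega_i$, and $\varrho=\sum_i\omega_i$. Roots have squared length $2$ and are
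identified with coroots. A weight $\mu$ gives a function $e^\mu$ of $a\in\bT$,
and $u^\gamma\in\bT$ is defined by $e^\mu(u^\gamma)=u^{(\mu,\gamma)}$. We write
$\alpha=\alpha_k$ and $\omega=\omega_k$.

For $\gamma\in\Phi$ and integers $r,s$, put
\begin{equation}
D_{\gamma,r,s}=\{a\mid e^\gamma(a)\,q_1^rq_2^s=1\},\qquad
a'=a\,q_2^{s\gamma}\quad(a\in D_{\gamma,r,s}).
\end{equation}
This hypersurface is irreducible, since $\gamma$ is primitive in the weight
lattice. For $r,s\ge1$ we call it a \emph{Kac divisor} of level $rs$. In that
case $e^\gamma(a')=q_1^{-r}q_2^s$, so a generic $a'$ lies on no Kac divisor. If
$f$ has at most a simple pole along $D_{\gamma,r,s}$, we denote by
$\Res_{\gamma,r,s}f$ the restriction of $(1-e^\gamma q_1^rq_2^s)f$ to it.

For a real weight $\xi$ and a Laurent polynomial $f$, let $\deg_\xi f$ be the
maximum of $(\mu,\xi)$ over the monomials $e^\mu$ of $f$. We extend $\deg_\xi$
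to rational functions. For a Laurent polynomial $f\ne0$ and $\xi\neq0$:
\begin{itemize}
\item[(D1)] $\deg_\xi f+\deg_{-\xi}f\ge0$.
\item[(D2)] If $f$ is $W$-invariant, then $\deg_\xi f\ge0$, with equality only
for constants.
\end{itemize}
The second fact holds because a nonzero $W$-orbit spans the weight space and
sums to zero. Finally, let $\cR$ be the localization of the polynomial ring in
the $e^{-\alpha_i}$ at the origin. Its elements have $\deg_\xi\le0$ for every
dominant $\xi$.

\subsection{Deformed $\cW$-algebra}

Following \cite{FR}, take bosons $y_{i,m}$ $(m\ne0)$ with
\[
b_{j,m}=(p^{m/2}+p^{-m/2})y_{j,m}-\sum_{i\sim j}y_{i,m},\qquad
[y_{i,m},b_{j,m'}]=-\delta_{ij}\,\delta_{m+m',0}\,\frac{c_m}{m},
\]
where $i\sim j$ means that the nodes are adjacent. Put
\[
Y_i(z)=\no{\exp\sum_{m\ne0}y_{i,m}z^{-m}},\qquad
A_j(z)=\no{\exp\sum_{m\ne0}b_{j,m}z^{-m}} .
\]
Let $F=\bigoplus_nF_n$ be the Fock space with vacuum $|0\rangle$, and let
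$d(n)=\dim F_n$. The currents $T_i(z)$ are defined in \eqref{eq:T}. They depend
on $a\in\bT$, and $F(a)$ denotes $F$ with this action. The mode $T_{i,m}$ lowers
the level by $m$. We use only the following properties, proved in Appendix A.

\begin{itemize}
\item[(T1)] $T_i(z)=\sum_ve^{\omega_i-v}\,T_i^v(z)$ is a finite sum over
$v\in\sum_j\bZ_{\ge0}\alpha_j$, with $T^v_i$ independent of $a$. We have
$T_i^0=Y_i(z)$ and $T_i^{\alpha_i}=\no{Y_i(z)A_i(p^{1/2}z)^{-1}}$. No other
multiple of a simple root occurs as $v$.
\item[(T2)] For $r\ge0$, $s\ge1$ and $a\in D_{\alpha_j,r,s}$ there is a map
$\Sigma:F(a')\to F(a)$ which commutes with all $T_{i,m}$, raises the level by
$rs$, and satisfies $\Sigma|0\rangle\ne0$.
\end{itemize}

For $r=0$ the point $a'$ is the reflection $s_ja$. Hence a vacuum expectation
value $\langle0|T_{i_1,m_1}\cdots T_{i_l,m_l}|0\rangle$ agrees with its
$s_j$-transform on infinitely many hypersurfaces. It follows that \emph{all
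vacuum expectation values are $W$-invariant Laurent polynomials}. In particular
the functions
\[
u_i(a)=\langle0|T_{i,0}|0\rangle=e^{\omega_i}+(\text{lower weights})
\]
generate the ring of invariants \cite[VI.3.4]{Bou}, so they separate
$W$-orbits.

\subsection{Kac determinant}

Let $\lambda$ be a partition of $n$ whose parts are colored by the nodes. List
its parts as $m_1\le\dots\le m_l$, with colors $i_1,\dots,i_l$, breaking ties in
a fixed way. Put
\[
T_\lambda=T_{i_1,m_1}\cdots T_{i_l,m_l},\qquad
T_{-\lambda}=T_{i_l,-m_l}\cdots T_{i_1,-m_1},\qquad
\omega_\lambda=\omega_{i_1}+\dots+\omega_{i_l}.
\]
In a fixed basis of $F_n$, let $\Pi_n$ be the square matrix with rows
$\langle0|T_\lambda$, and $\Pi_n^*$ the one with columns
$T_{-\lambda}|0\rangle$. The Gram matrix $K_n=\Pi_n\Pi_n^*$ is $W$-invariant.
With $E={\rm diag}(e^{\omega_\lambda})$ we claim that
\begin{equation}
E^{-1}\Pi_n\ \text{ and }\ \Pi_n^*E^{-1}\ \text{ are invertible over }\cR .
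\label{eq:lead}
\end{equation}

By (T1) it suffices to check invertibility with $T_i$ replaced by $Y_i$. Write
$\exp\sum_{m>0}y_{i,m}z^{-m}=\sum_mH_{i,m}z^{-m}$. The $H_{i,m}$ with $m>0$
freely generate the algebra of annihilation operators. Normal ordering of
$Y_{i_1}(z_1)\cdots Y_{i_l}(z_l)$ produces a power series in the $z_{j'}/z_j$,
$j<j'$, with constant term $1$. So the row $\lambda$ is
$\langle0|\prod_jH_{i_j,m_j}$ plus terms in which weight has moved from earlier
parts to later ones. Such a move strictly increases $\sum_jm_j^2$, and the
matrix is unitriangular. The columns are treated in the same way.

\begin{prop}\label{p:kac}
Up to a factor in $\bF^\times$,
\begin{equation}
\det K_n=\prod_{\gamma\in\Phi}\ \prod_{r,s\ge1,\ rs\le n}
(1-e^\gamma q_1^rq_2^s)^{d(n-rs)} .
\label{eq:kac}
\end{equation}
At the generic point of a Kac divisor $D_{\alpha_j,r,s}$ with $rs\le n$, the
matrix $\Pi_n^*$ is invertible, and $\Pi_n^{-1}$ has a simple pole whose residue
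has image $\Sigma F_{n-rs}$.
\end{prop}

\begin{proof}
We use induction on $n$. Let $a\in D_{\alpha_j,r,s}$ be generic. By induction
$\Pi_{n-rs}(a')$ is invertible. So any nonzero vector of level $n-rs$ in $F(a')$
is sent to a nonzero multiple of $|0\rangle$ by some $T_\lambda$. Hence $\Sigma$
is injective on $F_{n-rs}$. Its image lies in $\ker\Pi_n(a)$, because
$\langle0|\Sigma=0$. Thus $\det\Pi_n$ vanishes along the divisor to order at
least $d(n-rs)$.

By $W$-invariance the right side of \eqref{eq:kac} divides the left side. Put
$M=\sum_{rs\le n}d(n-rs)$. The number of $\lambda$ having at least $s$ parts of
size $r$ and a given color is $d(n-rs)$, so $\sum_\lambda\omega_\lambda=M\varrho$.
By \eqref{eq:lead} both sides of \eqref{eq:kac} have
$\deg_\varrho=2M(\varrho,\varrho)$. Their ratio is constant by (D2).

The order of $\det\Pi_n$ is therefore exactly $d(n-rs)$, and that of
$\det\Pi^*_n$ is zero. The corank of $\Pi_n$ equals this order, so the Smith
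normal form gives the last assertion.
\end{proof}

\subsection{Deformed Gaiotto state}

Write $|G\rangle=\sum_n\Lambda^{hn}|G_n\rangle$ with $|G_n\rangle\in F_n$. The
dual state $\langle G|=\langle0|+\cdots$ is defined by
$\langle G|T_{i,-m}=\delta_{i,k}\delta_{m,1}\Lambda^h\langle G|$ for $m\ge1$.

\begin{prop}\label{p:G}
If $a$ lies on no Kac divisor, then $|G\rangle$ and $\langle G|$ exist and are
unique.
\end{prop}

\begin{proof}
Let $*$ be the colored partition with $T_*=T_{k,1}^n$. The conditions force
\[
\langle0|T_\lambda|G_n\rangle=\delta_{\lambda,*}
=\langle G_n|T_{-\lambda}|0\rangle .
\]
These equations have unique solutions, which we take as the definition. By
\eqref{eq:lead} their components lie in $e^{-n\omega}\cR$. Existence follows
from a deformed version of the degree counting used in 4D \cite{KMST,BFN}.

Let $X=T_{i_1,m_1}\cdots T_{i_l,m_l}$ be any word in positive modes of total
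level $n$. Then
\[
\langle0|X|G_n\rangle=\sum_\lambda\langle0|XT_{-\lambda}|0\rangle\,
(K_n^{-1})_{\lambda*}
\]
is $W$-invariant, with poles only on Kac divisors. It is regular along
$D_{\alpha_j,r,s}$ by Proposition~\ref{p:kac}, since $\langle0|X\Sigma=0$. Every
Kac divisor is $W$-conjugate to one of these, so it is a Laurent polynomial.
Moreover
\begin{equation}
\deg_\omega\langle0|X|G_n\rangle\le
\sum_{j=1}^l(\omega_{i_j},\omega)-n(\omega,\omega).
\label{eq:bound}
\end{equation}

The positive numbers $x_i=(\omega_i,\omega)$ satisfy $2x_i=\sum_{j\sim i}x_j$
for $i\ne k$. They therefore grow linearly along each leg of the diagram towards
$k$, and $x_i<x_k$ for $i\ne k$. Since $l\le n$, the right side of
\eqref{eq:bound} is negative unless $X=T_{k,1}^n$. By (D2),
$\langle0|X|G_n\rangle=0$ for every other word. Taking $X=T_\lambda T_{i,m}$
gives \eqref{eq:G}.

The proof for $\langle G|$ is the same. There regularity along
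$D_{\alpha_j,r,s}$ follows from the invertibility of $\Pi_n^*$.
\end{proof}

\subsection{Poles of the inner product}

Put $N_n=\langle G_n|G_n\rangle=(K_n^{-1})_{**}$.

\begin{prop}\label{p:N}
The function $N_n$ is $W$-invariant and lies in $e^{-2n\omega}\cR$. Its poles
are simple and lie on Kac divisors of level at most $n$. For $rs\le n$,
\begin{equation}
\Res_{\gamma,r,s}N_n=(\Res_{\gamma,r,s}N_{rs})\;N_{n-rs}(a').
\label{eq:resN}
\end{equation}
The poles of $N_{n,i}=\langle G_n|T_{i,0}|G_n\rangle$ obey the same
restrictions, and
\begin{equation}
\Res_{\gamma,r,s}N_{n,i}=u_i(a')\Res_{\gamma,r,s}N_n\qquad(rs=n).
\label{eq:resNi}
\end{equation}
\end{prop}

\begin{proof}
Both functions are expressed by $K_n^{-1}$ and vacuum expectation values. So they
are $W$-invariant, and we may take $\gamma=\alpha_j$. Along this divisor
$\langle G_n|$ is regular and $|G_n\rangle$ has at most a simple pole.

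The residues of the $|G_n\rangle$ lie in $\Sigma F(a')$ and satisfy the same
linear equations as the $|G_n\rangle$. Likewise the covectors
$\langle G_n|\Sigma$ satisfy the dual equations on $F(a')$. By uniqueness in
$F(a')$,
\[
\Res_{\gamma,r,s}|G_n\rangle=C\,\Sigma|G_{n-rs}(a')\rangle,\qquad
\langle G_n|\Sigma=C^*\langle G_{n-rs}(a')|,
\]
where $C$ and $C^*$ are functions on the divisor that do not depend on $n$. Both
formulas follow.
\end{proof}

Next we study how two poles of the top level meet. Let $rs=r's'=n$ and
$\gamma\ne\pm\alpha$, and let $I$ be an irreducible component of
$D_{\alpha,r,s}\cap D_{\gamma,r',s'}$.

\begin{prop}\label{p:double}
No third Kac divisor of level at most $n$ contains $I$. The function
$\Res_{\alpha,r,s}N_n$ has no pole along $I$, unless $(\alpha,\gamma)=1$ and
$(r',s')=(r,s)$.
\end{prop}

\begin{proof}
The roots $\beta$ with $e^\beta$ constant on $I$ are those in the span of
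$\alpha$ and $\gamma$. They form a system $\Phi'$ of type $A_1\times A_1$ or
$A_2$. If $(\alpha,\gamma)=-1$, the root $\alpha+\gamma$ gives a divisor of level
$(r+r')(s+s')>n$. If $(\alpha,\gamma)=1$, then
$e^{\gamma-\alpha}=q_1^{r-r'}q_2^{s-s'}$ on $I$, and $(r-r')(s-s')\le0$. This
proves the first claim.

Multiply $N_n$ and $N_{n,i}$ by
$(1-e^\alpha q_1^rq_2^s)(1-e^\gamma q_1^{r'}q_2^{s'})$ and call the results $U$
and $U_i$. They are regular at the generic point of $I$. The two divisors are
transversal, so it suffices to show $U|_I=0$. Applying \eqref{eq:resNi} on each
divisor gives
\[
U_i=u_i(aq_2^{s\alpha})\,U=u_i(aq_2^{s'\gamma})\,U\qquad\text{on }I .
\]

Suppose $U|_I\ne0$. Then some $w\in W$ satisfies
$w(aq_2^{s\alpha})=aq_2^{s'\gamma}$ for all $a\in I$. This $w$ fixes
$\{\alpha,\gamma\}^\perp$ pointwise, so it lies in the Weyl group of $\Phi'$.
Comparing powers of $q_1$, we see that $w$ preserves the linear form $\varphi$
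with $\varphi(\alpha)=r$ and $\varphi(\gamma)=r'$. Outside the excluded case
$\varphi$ vanishes on no root of $\Phi'$. Hence $w=1$ and $s\alpha=s'\gamma$, a
contradiction.
\end{proof}

\subsection{Instanton partition function}

Let $\Bun^n$ be the moduli space of $\bG$-bundles on $\bP^2$ with second Chern
class $n$, trivialized on the line at infinity. The torus $\bT\times(\bC^*)^2$
acts on it. We define
\[
Z_n(a,q_1,q_2)={\rm ch}\,\bC[\Bun^n],
\]
where the coordinates of $\bC^2$ have weights $q_1,q_2$. For $SU(N)$ this is
Nekrasov's 5D partition function \cite{NY}. The series $Z_n$ is the expansion of
a $W$-invariant rational function. Put
$B_\gamma=\{\beta\in\Phi\mid(\beta,\gamma)=1\}$. The following is proved in
Appendix B.

\begin{prop}\label{p:Z}
For $n\ge1$ we have $\deg_\varrho Z_n<0$. The poles of $Z_n$ in $a$ are simple
and lie on Kac divisors of level at most $n$. For $rs\le n$,
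\begin{equation}
\Res_{\gamma,r,s}Z_n=R_{\gamma,r,s}(a)\,Z_{n-rs}(a'),
\label{eq:resZ}
\end{equation}
where
\begin{equation}
\frac1{R_{\gamma,r,s}}=
\prod_{\substack{-r<i\le r,\ -s<j\le s\\ (i,j)\ne(0,0)}}(1-q_1^iq_2^j)\
\prod_{\beta\in B_\gamma}\prod_{i=1}^r\prod_{j=1}^s(1-e^\beta q_1^iq_2^j).
\label{eq:R}
\end{equation}
\end{prop}

We need the growth of $R_{\alpha,r,s}$, and here the trivalence of $k$ enters.
Let $B^+$ be the set of positive roots in $B_\alpha$. The map
$\beta\mapsto\alpha-\beta$ exchanges $B^+$ with its complement in $B_\alpha$.
From $\sum_{\beta\in\Phi}(\beta,\alpha)^2=4h$ we get $|B^+|=h-2$. We claim that
\begin{equation}
\nu:=\sum_{\beta\in B^+}(\beta-\alpha/2)=2\omega-\alpha .
\label{eq:nu}
\end{equation}

Clearly $(\nu,\alpha)=0$. If $j\neq k$ is not adjacent to $k$, then $s_j$
permutes $B^+$, so $(\nu,\alpha_j)=0$. Let $j,j'$ be two neighbors of $k$. The
root $\eta=\alpha_j+\alpha+\alpha_{j'}$ is orthogonal to $\alpha$. Its reflection
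permutes the elements of $B^+$ other than $\alpha+\alpha_j$ and
$\alpha+\alpha_{j'}$, and each of these two has product $1$ with $\eta$. Hence
$(\nu,\alpha_j)+(\nu,\alpha_{j'})=2$. This holds for all three pairs of
neighbors, so $(\nu,\alpha_j)=1$, which proves \eqref{eq:nu}.

From now on let $\xi=\varrho-\omega$ and $L=2(\omega,\xi)>0$. Since
$(\xi,\alpha)=0$, the degrees $\deg_{\pm\xi}$ are defined for functions on
$D_{\alpha,r,s}$. By \eqref{eq:nu},
\begin{equation}
\deg_{\pm\xi}\prod_{\beta\in B_\alpha}(1-e^\beta q_1^iq_2^j)=L,\qquad
\deg_{\pm\xi}R_{\alpha,r,s}=-rsL .
\label{eq:degR}
\end{equation}

\subsection{Comparison of the two sides}

For functions with simple poles on Kac divisors and no other poles,
$\Res_{\alpha,r,s}$ does not increase $\deg_{\pm\xi}$. Indeed, restriction can
only lower the degree of the numerator, and it preserves the degree of each
remaining factor of the denominator. Also $-\xi$ is $W$-conjugate to $\xi$,
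because diagram automorphisms fix $k$. Proposition~\ref{p:N} thus gives
\begin{equation}
\deg_{\pm\xi}\Res_{\alpha,r,s}N_n\le-nL .
\label{eq:degN}
\end{equation}

We need one explicit computation, at level one. Write $\simeq$ for equality up to
terms of lower $\deg_\xi$. The leading terms are found by setting
$e^{-\alpha_j}=0$ for $j\ne k$ in $e^{-\omega_i}T_i$. By (T1),
$\langle0|T_{i,1}\simeq e^{\omega_i}\langle0|y_{i,1}$ and
$T_{i,-1}|0\rangle\simeq e^{\omega_i}y_{i,-1}|0\rangle$ for $i\ne k$. Modulo
these oscillators,
\[
\langle0|T_{k,1}\simeq e^\omega(1-p^{-1}e^{-\alpha})\langle0|y_{k,1},\qquad
T_{k,-1}|0\rangle\simeq e^\omega(1-pe^{-\alpha})\,y_{k,-1}|0\rangle .
\]
Therefore
\[
|G_1\rangle\simeq\frac{-e^{-\omega}\,b_{k,-1}|0\rangle}{c_1(1-p^{-1}e^{-\alpha})},
\qquad
\langle G_1|\simeq\frac{-e^{-\omega}\langle0|b_{k,1}}{c_1(1-pe^{-\alpha})},
\]
and
\[
N_1\simeq\frac{p(1+p)\,e^{\alpha-2\omega}}
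{(1-q_1)(1-q_2)(1-pe^\alpha)(1-pe^{-\alpha})}.
\]
On $D_{\alpha,1,1}$ we have $e^\alpha=p^{-1}$. Since $h$ is even, \eqref{eq:nu}
gives
$\prod_{\beta\in B_\alpha}(1-pe^\beta)\simeq p^{h/2-1}e^{2\omega-\alpha}$ there.
It follows that
\begin{equation}
\Res_{\alpha,1,1}N_1\simeq
\frac{p\,e^{\alpha-2\omega}}{(1-q_1)(1-q_2)(1-p)}
\simeq p^{h/2}R_{\alpha,1,1}.
\label{eq:one}
\end{equation}

\begin{thm}
Let $\bG$ be of type $D_N$ $(N\ge4)$, $E_6$, $E_7$ or $E_8$. Then
\[
\langle G_n|G_n\rangle=p^{hn/2}Z_n\qquad\text{for all }n\ge0 .
\]
\end{thm}

\begin{proof}
The case $n=0$ is trivial. Assume the result below level $n$, and put
$\Delta=N_n-p^{hn/2}Z_n$. By \eqref{eq:resN} and \eqref{eq:resZ}, the residues of
$\Delta$ vanish on all Kac divisors of level less than $n$.

Let $rs=n$, and consider
\[
\delta=\Res_{\alpha,r,s}\Delta=\Res_{\alpha,r,s}N_n-p^{hn/2}R_{\alpha,r,s}.
\]
Its poles lie on the intersections of $D_{\alpha,r,s}$ with other Kac divisors
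of level $n$. They are simple, by the first part of
Proposition~\ref{p:double}. Let $I$ be a component of such an intersection, and
suppose that the other divisor is not of the form $D_{\beta,r,s}$ with
$\beta\in B_\alpha$. Then $\Res_{\alpha,r,s}N_n$ is regular along $I$. So is
$R_{\alpha,r,s}$, since its poles lie on the divisors $D_{\beta,i,j}$ of
\eqref{eq:R}, and none of these contains $I$. Hence
\[
f=\delta\prod_{\beta\in B_\alpha}(1-e^\beta q_1^rq_2^s)
\]
is a Laurent polynomial on $D_{\alpha,r,s}$.

By \eqref{eq:degR} and \eqref{eq:degN}, $\deg_{\pm\xi}f\le-(n-1)L$. For $n=1$,
\eqref{eq:one} gives in addition $\deg_\xi f<0$. In every case (D1) forces $f=0$.

All roots are conjugate to $\alpha$, so $\Delta$ is a $W$-invariant Laurent
polynomial. Propositions~\ref{p:N} and \ref{p:Z} give $\deg_\varrho\Delta<0$, and
(D2) yields $\Delta=0$.
\end{proof}

\section{Summary and discussion}

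We have extended the Awata--Yamada relation to all simply-laced gauge groups
outside type $A$. The proof also gives a finite algorithm for both sides. For
$n\geq1$ the function $u\mapsto Z_n(au^{2\varrho})$ vanishes at $0$ and $\infty$.
Its partial fraction expansion, evaluated at $u=1$, is
\begin{equation}
Z_n(a)=\sum_{\gamma\in\Phi}\ \sum_{rs\le n}\
\sum_{u:\ au^{2\varrho}\in D_{\gamma,r,s}}
\frac{R_{\gamma,r,s}(au^{2\varrho})\;Z_{n-rs}(au^{2\varrho}q_2^{s\gamma})}
{2(\varrho,\gamma)\,(1-u^{-1})},
\end{equation}
with $Z_0=1$. This applies in particular to the groups $E_{6,7,8}$, for which no
ADHM construction is known.

We have not treated matter fields, non-simply-laced groups, or special values of
$(q,t)$. It would also be interesting to realize $F$ as a $K$-theoretic analog of
the intersection cohomology used in \cite{BFN}, with $|G\rangle$ as the class of
the structure sheaf.

\appendix
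\section{Currents and screening operators}

\subsection{Definition of the currents}

Fix a node $i$. Let $\fM(v)$ be the Nakajima quiver variety with dimension vector
$v$ and a one-dimensional framing at $i$. We use the following facts from
\cite{Nak98,Nak01}.

The variety $\fM(v)$ is smooth. It is empty unless $\omega_i-v$ is a weight of
the irreducible representation with highest weight $\omega_i$. The group $\bC^*$
scales all arrows, and its fixed locus is projective. We identify its basic
character with $\tau=p^{1/2}$. The tautological bundles form complexes
\[
\tau^{-1}\cV_j\longrightarrow\cO^{\delta_{ij}}\oplus\bigoplus_{l\sim j}\cV_l
\longrightarrow\tau\cV_j ,
\]
in which the first map is injective on fibers. Let $\cE_j$ be its cokernel. The
class $\cC_j=\cE_j-\tau\cV_j$ has rank $(\omega_i-v,\alpha_j)$. Finally, the
pairs $V\subset V'$ form the Hecke correspondence
$\fP\subset\fM(v)\times\fM(v+\alpha_j)$, which is smooth, closed and of half the
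dimension of the product.

For an equivariant $K$-class $f$ on such a variety $X$, put
\[
\int_Xf=t^{\dim X/2}\sum_l(-t)^{-l}\chi(X,\Omega_X^l\otimes f),
\]
where $\chi$ is defined by localization. The currents are \cite{Nek,KP}
\begin{equation}
T_i(z)=\sum_ve^{\omega_i-v}\int_{\fM(v)}{\mathcal Y}_v(z),\qquad
{\mathcal Y}_v(z)=\no{\exp\sum_{j}\sum_{m\ne0}\psi^{-m}(\cC_j)\,y_{j,m}z^{-m}},
\label{eq:T}
\end{equation}
where the $\psi^m$ are Adams operations. The varieties $\fM(0)$ and
$\fM(\alpha_i)$ are points, and $\cV_i=\tau$ on the latter. This gives (T1).

\subsection{One screening operator}

Let $\Gamma$ be the multiplicative class whose value on a line bundle is
\[
\Gamma(\ell)=\frac{t^{1/2}-t^{-1/2}\ell^{-1}}{1-\ell^{-1}},\qquad\text{so that}
\quad\Gamma(\ell)^{-1}=\Gamma(t^{-1}\ell^{-1}).
\]
On $\fP$ put $\cL=\tau^{-1}\cV'_j/\cV_j$. Given $V$, choosing $V'$ means choosing
a line $\cL\subset\cE_j$ that maps to zero in $\tau\cV_j$. Given $V'$, choosing
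$V$ means choosing a quotient line $p\cL$ of $\tau\cV'_j$ that kills the image of
$\cE'_j$. In both descriptions $\fP$ is a zero scheme of the expected dimension
in a projective bundle.

Let $f(w)$ be a Laurent polynomial with coefficients in the $K$-theory of the
base. The Koszul resolution and the projective bundle formula give
\begin{align*}
\int_\fP f(\cL)&=\int_{\fM(v)}\sum_\ell f(\ell)\,\Gamma(\cC_j/\ell-1),\\
\int_\fP f(q\cL)&=\int_{\fM(v+\alpha_j)}\sum_{\ell'}f(t\ell')\,
\Gamma(-\ell'\,\cC_j'^{\,*}-1),
\end{align*}
where $\ell$ and $\ell'$ run over the Chern roots of $\cE_j$ and $\tau\cV_j'$.
On the fixed locus, the poles of $\Gamma(\cC_j/w)$ lie in the two disjoint sets
$\tau^\bZ$ and $t\tau^\bZ$. Let $\res'$ and $\res''$ be the sums of residues over
these sets. The formulas become
\begin{equation}
\begin{aligned}
\int_{\fM(v)}\res'\,\Gamma(\cC_j/w)f(w)\frac{dw}w
&=-(t^{1/2}-t^{-1/2})\int_\fP f(\cL),\\
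\int_{\fM(v+\alpha_j)}\res''\,\Gamma(\cC'_j/w)f(w)\frac{dw}w
&=+(t^{1/2}-t^{-1/2})\int_\fP f(q\cL).
\end{aligned}
\label{eq:hecke}
\end{equation}

The oscillator part of the screening current is
\[
S_j(w)=\no{\exp\sum_{m\ne0}\frac{p^{-m/2}}{q^{-m}-1}\,b_{j,m}w^{-m}},\qquad
S_j(qw)=\no{A_j(\tau w)S_j(w)} .
\]
It commutes with $Y_l$ for $l\ne j$. The contractions of $Y_j(z)S_j(w)$ and
$S_j(w)Y_j(z)$ are expansions of $t^{-1/2}\Gamma(z/w)$ and $t^{1/2}\Gamma(z/w)$.
If $t\,e^{\alpha_j}(a)=q^\mu$ with $\mu\in\bZ$, define
\[
Q_j:F(a)\to F(at^{\alpha_j}),\qquad
Q_j=\text{the constant term of }w^\mu S_j(w).
\]

We claim that $Q_j$ commutes with $T_i(z)$. Put
\[
\Psi_v(w)=e^{\omega_i-v}(at^{\alpha_j/2})\,w^\mu\,\no{{\mathcal Y}_v(z)S_j(zw)} .
\]
The two products of $T_i(z)$ with $w^\mu S_j(zw)$ are the expansions at $w=0$ and
$w=\infty$ of $\sum_v\int_{\fM(v)}\Gamma(\cC_j/w)\Psi_v(w)$. The difference of
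their constant terms is, up to sign, the sum of the residues at all other poles.
By \eqref{eq:hecke} it is proportional to
\[
\sum_v\int_\fP\big(\Psi_{v+\alpha_j}(q\cL)-\Psi_v(\cL)\big).
\]
On $\fP$ we have
${\mathcal Y}_{v+\alpha_j}(z)=\no{{\mathcal Y}_v(z)A_j(z\tau\cL)^{-1}}$. Also
$e^{\alpha_j}(at^{\alpha_j/2})=q^\mu$. With the difference equation for $S_j$,
this shows that each integrand vanishes.

\subsection{Proof of (T2)}

For a symmetric Laurent polynomial $f(w_1,\dots,w_s)$, let $\langle f\rangle$ be
the coefficient of $1$ in its expansion in Macdonald Laurent polynomials. For
$t=q^\kappa$ with $\kappa$ a positive integer, orthogonality
\cite[VI.9]{Mac} shows that $\langle f\rangle$ is a fixed nonzero multiple of the
constant term of $f\prod_{l\ne l'}(w_l/w_{l'};q)_\kappa$. Define
\[
\Sigma=\big\langle(w_1\cdots w_s)^{-r}\,\no{S_j(w_1)\cdots S_j(w_s)}\big\rangle .
\]
It raises the level by $rs$. The components of
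$\no{S_j(w_1)\cdots S_j(w_s)}|0\rangle$ span all symmetric polynomials, including
$(w_1\cdots w_s)^r$. So $\Sigma|0\rangle\ne0$.

Now specialize to $t=q^\kappa$ with $\kappa\ge2$. All matrix elements above are
regular there. The contraction of $S_j(w_1)S_j(w_2)$, with $x=w_2/w_1$, is
\[
\frac{(x;q)_\infty(px;q)_\infty}{(tx;q)_\infty(qx;q)_\infty}
=(-x)^\kappa q^{-\kappa(\kappa-1)/2}\,(x;q)_\kappa\,(x^{-1};q)_\kappa .
\]
For $a\in D_{\alpha_j,r,s}$ the composite $Q_j^s:F(a')\to F(a)$ is defined. Its
$l$-th factor from the left has $\mu=-r+\kappa(s+1-2l)$. The factors $x^\kappa$
contribute $w_l^{\kappa(2l-s-1)}$, leaving $w_l^{-r}$. Hence $Q_j^s$ is a nonzero
multiple of $\Sigma$.

So $\Sigma$ commutes with the currents for $t=q^\kappa$, $\kappa=2,3,\dots$. Each
matrix element of the commutator is a Laurent polynomial on $D_{\alpha_j,r,s}$
whose coefficients are rational in $q^{1/2},t^{1/2}$. It therefore vanishes
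identically.

\section{Poles of the instanton partition function}

\subsection{A resolution by stable maps}

We use the following standard facts; see \cite{BFG}. The Kashiwara scheme
$\cG=\bG((y^{-1}))/\bG[y]$ classifies $\bG$-bundles on $\bP^1_y$ trivialized on
the formal neighborhood of $\infty$. Let $o$ be its base point. The trivial
bundles form the open cell $\exp(y^{-1}{\mathfrak g}[[y^{-1}]])\,o$, whose
complement is a divisor generating the Picard group. The variety $\Bun^n$ is
smooth, irreducible and symplectic, of dimension $2hn$. It is the space of maps
$f:\bP^1_x\to\cG$ of degree $n$ with $f(\infty)=o$. The torus acts by
$f(x,y)\mapsto a\,f(q_1x,q_2y)$.

Let $\cM^n$ be the stack of genus zero stable maps $C\to\bP^1_x\times\cG$ of
degree $(1,n)$ which have no bubble over $x=\infty$ and send that point to $o$.
We show that
\begin{equation}
Z_n=\chi(\cM^n,\cO).
\label{eq:chi}
\end{equation}
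Since $\cG$ is infinite-dimensional, we first check smoothness and properness.

A point of $\cM^n$ gives a bundle on $C\times\bP^1_y$, trivialized along
$x=\infty$ and $y=\infty$. Take a representation $V$, twist the associated bundle
by $\cO(-\{x=\infty\})$, and push it forward to $\bP_y^1$. The result vanishes
near $y=\infty$. So it is a torsion sheaf in degree one, whose length $l$ is the
second Chern class of the associated bundle. For $V={\mathfrak g}$ this shows
that framed bundles have no infinitesimal automorphisms and no obstructions.
Hence $\cM^n$ is smooth over the smooth stack of curves $C\to\bP^1_x$, and
$\Bun^n$ is dense in it.

Now take $V$ faithful and self-dual. Let $\theta(y)\in\bA^l$ be the
characteristic polynomial of $y$ on the torsion sheaf. It annihilates that sheaf,
so $\theta$ times any framing vector along $x=\infty$ extends to
$C\times\bA_y^1$. Together with self-duality, this shows that the lattices in
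$V((y^{-1}))$ defined by the points of $C$ lie between $\theta V[y]$ and
$\theta^{-1}V[y]$. The $\bG$-lattices with this property form a closed subscheme
${\mathcal Y}\subset\bP^{l'}\times\bA^l$, through the Pl\"ucker embedding. Thus
$\cM^n$ is locally closed in the Kontsevich stack of $\bP^1_x\times{\mathcal Y}$
over $\bA^l$. In particular it is a separated Deligne--Mumford stack of finite
type.

Givental's morphism \cite{Giv} sends a stable map to a tuple of polynomials in
$x$. The tuple represents the main component, and has common zeros where bubbles
are attached. This morphism is proper. The based maps are the preimage of the
affine space ${\mathcal Q}$ of tuples with leading coefficient $o$, and the
requirement that $\theta$ be the characteristic polynomial is closed. So
$\cM^n\to{\mathcal Q}\times\bA^l$ is proper.

Let $X^n$ be its Stein factorization. This is a normal affine variety, contracted
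to a point by the dilations of $\bC^2$. The subspace $\Bun^n$ is the preimage of
the tuples without common zeros, and the morphism is injective on it. So $\Bun^n$
is open in $X^n$.

Consider a stable map whose main component has degree $n-m$. There are at most
$m$ attaching points. There are also at most $m$ values of $y$ for which the
bundle is nontrivial on some bubble, because nontrivial bundles form a divisor of
degree one. These data and the main component determine the image in $X^n$ up to
finitely many choices. Hence $X^n\setminus\Bun^n$ has codimension at least
$2h-2\ge4$, and $\bC[X^n]=\bC[\Bun^n]$.

A normal variety with a symplectic form on its smooth locus, and with singular
locus of codimension at least four, has rational singularities \cite{Fle,Bea}.
The coarse space of $\cM^n$ has quotient singularities and is proper and
birational over $X^n$. This proves \eqref{eq:chi}. Below we use the $K$-theoretic
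localization theorem \cite{Tho,KS}, passing to a finite cover of the torus where
the stack requires it.

\subsection{Decay}

Localization writes $Z_n$ as a sum of terms
$\chi({\mathcal F},{\rm Sym}\,{\mathcal N}^*)$ over the fixed components
${\mathcal F}\subset\cM^n$, which are proper. Here ${\mathcal N}$ is the normal
bundle. Such a term has negative $\deg_\varrho$ as soon as one $\bT$-weight $\mu$
of ${\mathcal N}^*$ has $(\mu,\varrho)>0$.

Every component has such a weight. Otherwise $\bC[\Bun^n]$, which embeds in the
completed local ring at a point of ${\mathcal F}$, would have none. But for
$n\ge1$ it is a nontrivial representation of $\bG$. Thus $\deg_\varrho Z_n<0$.

\subsection{Location of the poles}

The function $Z_n$ is regular at $g=(a,q_1,q_2)$ if $g$ has finitely many fixed
points in $X^n$. Let $g$ be a very general point of an irreducible polar
hypersurface $H$ that depends on $a$. Then $q_1$ and $q_2$ are generic. A fixed
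point has $\theta=y^l$, has common zeros only at $x=0$, and has a fixed main
component $f$. Since $H$ is polar, some such $f$ is nonconstant.

Near $x=\infty$ write $f=\exp(\sum_{r,s\ge1}f_{r,s}\,x^{-r}y^{-s})\,o$. The
component of $f_{r,s}$ of weight $-\gamma$ can be nonzero only if
$e^\gamma q_1^rq_2^s=1$ on $H$. Then $\gamma$ is a root and $H=D_{\gamma,r,s}$.
This determines $(\gamma,r,s)$, so
\[
f=f_c:=\exp(c\,x^{-r}y^{-s}e_{-\gamma})\,o,\qquad c\in\bC^*,
\]
where $e_{-\gamma}$ is a root vector. In the corresponding $SL_2$, with
$u=cx^{-r}$, we have
\[
\begin{pmatrix}1&uy^{-s}\\0&1\end{pmatrix}
\begin{pmatrix}0&-u\\u^{-1}&y^s\end{pmatrix}
=\begin{pmatrix}y^{-s}&0\\u^{-1}&y^s\end{pmatrix}.
\]
So $f_c(0)=o':=y^{s\gamma}o$. The same identity shows that the first basis vector
is a section of the rank two bundle $\cE$ of $f_c$ with zero scheme
$x^r=y^s=0$. Hence $f_c$ has degree $rs$, and $rs\le n$.

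\subsection{Residues}

Regard $S=D_{\gamma,r,s}$ as a subtorus of $\bT\times(\bC^*)^2$. Let $\phi$ be the
function on $\cM^n$ given by the coefficient of $e_{-\gamma}$ in $f_{r,s}$. Its
weight is $e^\gamma q_1^rq_2^s$. On the cone $(X^n)^S$ it vanishes only at the
vertex, so $\phi:(\cM^n)^S\to\bA^1$ is proper.

Localize \eqref{eq:chi} to $(\cM^n)^S$ and push forward by $\phi$. The result is
a multiple of $[\cO_{\bA^1}]$, and the coefficient is regular at the generic
point of $S$. This coefficient equals $(1-e^\gamma q_1^rq_2^s)Z_n$, so the pole
is at most simple. Its restriction to $S$ can be read from the fiber over
$1\in\bA^1$:
\begin{equation}
\Res_{\gamma,r,s}Z_n=
\chi\big((\cM^n)^S\cap\{\phi=1\},\ {\rm Sym}\,{\mathcal N}^*\big).
\label{eq:fiber}
\end{equation}
Here ${\mathcal N}$ is the normal bundle of $(\cM^n)^S$.

The fiber consists of $f_1$ with an $S$-fixed tree of bubbles of degree $m=n-rs$
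attached at $x=0$. Compare it with the stack $\cM^m(o')$ of stable maps based at
$o'$. Translation by $y^{s\gamma}$ identifies this stack with $\cM^m$, and $S$
then acts through $(a',q_1,q_2)$. A generic $a'$ lies on no Kac divisor. So the
$S$-fixed points of $\cM^m(o')$ are the same trees, attached to the constant map
$o'$.

In both stacks the tangent space contains the deformations of the tree and, if
$m>0$, the position and the smoothing of the node. These contributions agree. The
only further directions in $\cM^n$ are the deformations of the main component,
which form $T_{f_1}\Bun^{rs}$. Hence \eqref{eq:fiber} equals
\[
Z_m(a')\Big/\prod_w(1-w),
\]
where $w$ runs over the nontrivial $S$-weights of $T^*_{f_1}\Bun^{rs}$.

It remains to list these weights. The tangent space is
$H^1(\bP^2,{\rm ad}(-1))$. Under the root $SL_2$, the algebra ${\mathfrak g}$
splits into ${\mathfrak{sl}}_2$, one doublet $\{\beta,\beta-\gamma\}$ for each
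$\beta\in B_\gamma$, and singlets. The singlets contribute nothing.

From $0\to\cO\to\cE\to(x^r,y^s)\to0$ we get
$H^1(\cE(-1))\cong\bC[x,y]/(x^r,y^s)$. Its character is $e^{\gamma/2}J$, where
\[
J=\sum_{0\le i<r}\ \sum_{0\le j<s}q_1^iq_2^j .
\]
So the doublets contribute $\sum_{\beta\in B_\gamma}e^{-\beta}J^*$ to the
cotangent space. Replacing $\beta$ by $\gamma-\beta$ and using
$e^{-\gamma}=q_1^rq_2^s$, this becomes
\[
\sum_{\beta\in B_\gamma}\sum_{i=1}^r\sum_{j=1}^se^\beta q_1^iq_2^j .
\]
The ${\mathfrak{sl}}_2$ part is the cotangent space of the $SU(2)$ moduli space
at $\cE$. The framing space has character $e^{\gamma/2}(1+q_1^rq_2^s)$, so the
ADHM tangent complex gives
\[
(1+q_1^rq_2^s)J^*+p\,(1+q_1^{-r}q_2^{-s})J-(1-q_1)(1-q_2)JJ^*
=\sum_{-r<i\le r}\ \sum_{-s<j\le s}q_1^iq_2^j .
\]
The single trivial weight is the direction of $c$. This proves \eqref{eq:resZ}
and \eqref{eq:R}, and completes the proof of Proposition~\ref{p:Z}.

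\end{document}
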